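\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\s}{\subseteq}
\newcommand{\rs}{\mathbin\upharpoonright}
\newcommand{\br}{$\blacktriangleright$ }
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sy}{\mathbb S}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\rr}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\act}{act}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\ch{\textsf{\textup{CH}}}
\newcommand\sh{\textsf{\textup{SH}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
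\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The $\aleph_2$-Souslin hypothesis without large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that if $\zfc$ is consistent, then so is $\zfc$ together with the nonexistence of $\aleph_2$-Souslin trees.

Earlier models were obtained from a weakly compact cardinal, and it was conjectured that this is necessary.
Our model is a cofinality-preserving forcing extension of $L$.
In particular, $\square_{\omega_1}$ does not entail the existence of an $\aleph_2$-Souslin tree.
\end{abstract}
\maketitle

\section{Introduction}

Let $\kappa$ be a regular uncountable cardinal. A tree of height $\kappa$ is \emph{$\kappa$-Aronszajn} if all of its levels and chains have size $<\kappa$,
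and it is \emph{$\kappa$-Souslin} if, in addition, all of its antichains have size $<\kappa$.
The \emph{$\kappa$-Souslin hypothesis}, $\sh_\kappa$, asserts that there are no $\kappa$-Souslin trees.
For a tree $T$, we write $x_\downarrow$ for the set of predecessors of a node $x$, and $T\rs\vartheta$ for the union of the levels below $\vartheta$.

The consistency of $\sh_{\aleph_1}$ needs nothing beyond $\zfc$ \cite{ST}. For $\sh_{\aleph_2}$, the known proofs start from a weakly compact cardinal.
Mitchell and Silver \cite{Mit72} used it to get a model with no $\aleph_2$-Aronszajn trees, and Laver and Shelah \cite{LS} used it to get $\sh_{\aleph_2}$ together with $\ch$.
The preprint \cite{AG}, which addresses $\gch$, starts from the same hypothesis.

The published lower bounds depend on cardinal arithmetic. Jensen's construction \cite{Jen} of an $\aleph_2$-Souslin tree combines $\square_{\omega_1}$ with diamond.
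Shelah and Stanley \cite{SS82} proved that $\ch+\sh_{\aleph_2}$ makes $\aleph_2$ inaccessible in $L$,
and Rinot \cite{Rin} proved that $\gch+\sh_{\aleph_2}$ makes it weakly compact in $L$.
Lambie-Hanson and Rinot \cite[\S1.1]{LHR} survey these results as evidence for the long-standing conjecture that the consistency of $\sh_{\lambda^{++}}$ requires a weakly compact cardinal.
We refute this conjecture at $\lambda=\aleph_0$.

\begin{theorem}\label{main}
There is a cofinality-preserving forcing extension of $L$ in which there are no $\aleph_2$-Souslin trees.
\end{theorem}

Let us describe the obstacles, and the tools used to get around them.
Laver and Shelah destroy Souslin trees by specializing them. Over $L$, this cannot be done.
For instance, Brodsky and Rinot \cite[Corollary 5.2]{BR} construct there an $\aleph_2$-Souslin tree with an injective $\mathcal F^{\textup{fin}}_{\aleph_1}$-ascent path.
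This is a sequence $\langle f_\gamma:\omega_1\to T_\gamma\mid\gamma<\omega_2\rangle$ of functions, eventually injective off a finite set,
such that for all $\gamma<\gamma'$, $f_\gamma(i)$ is below $f_{\gamma'}(i)$ for all but finitely many $i$.
Such a tree remains nonspecial in every cofinality-preserving extension.

We shall instead add to each $\aleph_2$-Aronszajn tree a subset of size $\aleph_2$ that meets every $x_\downarrow$ in a countable set.
The iteration has length $\omega_3$. Its conditions are finite, and carry countable models as side conditions.
A model $Q$ forbids the nodes outside $Q$ that lie on a chain belonging to $Q$.
To preserve $\aleph_2$, we must allow a model $M$ to occur together with an isomorphic copy $Q$ of it that lies higher up.
The trees of \cite{BR} show that $Q$ may then forbid infinitely many chains inside $M$, and $M$ does not know which.

We cope with this by requiring each new node to split off a branch that is known in advance.
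Of the chains forbidden by $Q$, at most one follows this branch for long, and it is enough to place the node beyond the point where the two separate.
For this to work, isomorphic models have to see the same branches, although they see different parts of the generic filter.
We therefore prove, along with the preservation of cardinals, that the cofinal branches of $T\rs(N\cap\omega_2)$ are determined by the part of the generic filter that lies in $N$,
for suitable models $N$ of size $\aleph_1$.

Several ingredients are borrowed. Finite systems of isomorphic models are due to Todor\v{c}evi\'c \cite{Tod}.
Iterations in which each model is active only up to a marked stage are due to Asper\'o and Mota \cite{AM}, and the finite sets $F$ below are a form of Neeman's decorations \cite{Nee}.
Mitchell \cite{Mit09} used a square sequence to control intersections of side conditions. Lemma~\ref{compact} is a form of the argument of Baumgartner, Malitz and Reinhardt \cite{BMR}.
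Ruling out new branches by forcing twice with a quotient is a familiar idea; see \cite{Mit72} and \cite{Ung}.

\subsection{Organization of this paper}
Section~\ref{secmodels} collects the facts about countable models that we need.
In Section~\ref{secforcing}, we define the iteration, state its three properties (Theorem~\ref{induction}), and derive Theorem~\ref{main} from them.
These properties are proved by a simultaneous induction, in Sections \ref{seccc}, \ref{secgeneric} and \ref{secbranches}, respectively.
The argument of Section~\ref{secgeneric} is needed twice: for the iteration itself, and for a product of two copies of it over a model of size $\aleph_1$.
On a first reading, the reader may take $N=\emptyset$ throughout Sections \ref{secforcing}--\ref{secgeneric}, so that a \emph{system} is just a condition.

\subsection{Sample corollaries}

\begin{corollary} The theories $\zfc$ and $\zfc+\sh_{\aleph_2}$ are equiconsistent.\qed
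\end{corollary}

The next corollary shows that the arithmetic hypothesis cannot be dropped from the theorems of Jensen, Shelah--Stanley and Rinot quoted above.

\begin{corollary} If $\zfc$ is consistent, then so is $\zfc+\sh_{\aleph_2}$ together with all of the following:
\begin{enumerate}
\item $\aleph_2=(\aleph_2)^L$;
\item $\square_{\omega_1}$;
\item there exists a nonspecial $\aleph_2$-Aronszajn tree.
\end{enumerate}
\end{corollary}
\begin{proof} The model of Theorem~\ref{main} has the same cardinals as $L$, which gives (1) and (2). By \cite{SS88}, (2) entails (3).
\end{proof}

\section{Some theory of models}\label{secmodels}

Our ground model $V$ is the extension of $L$ by the countable partial functions from $\omega_1\times\omega_3$ to $\omega_1$. Let $f$ be the generic function.
Cofinalities are preserved, and $V$ satisfies $\ch$ and $2^{\aleph_2}=\aleph_3$. From $L$ (see \cite{Dev}) we inherit:
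\begin{itemize}
\item a $\square_{\omega_2}$-sequence $\langle C_\beta\mid\beta<\omega_3\rangle$;
\item distinct sets $k_\beta\s\omega_2$, for $\beta<\omega_3$, with $|\{k_\beta\cap\nu\mid\beta<\omega_3\}|\le\aleph_1$ for all $\nu<\omega_2$.
\end{itemize}
Fix surjections $e_\beta:\omega_2\to\beta$ for $0<\beta<\omega_3$ and $g_\gamma:\omega_1\to\gamma$ for $0<\gamma<\omega_2$, and let $e_0=\emptyset$.
Fix $\Phi:\omega_3\to H_{\omega_3}$ that takes every value cofinally often.
Let $\fA$ be the expansion of $(H_{\omega_3},\in)$ by all of these objects and a well-ordering.

A \emph{model} is a countable $K\prec\fA$ such that $f(\delta_K,\beta)=\otp(K\cap\beta)$ for all $\beta\in K\cap\omega_3$. Here $\delta_K=K\cap\omega_1$ is the \emph{height} of $K$.
The models form a stationary set, because the union of a generic sequence over a countable elementary submodel $K$ does not mention the row $\delta_K$ of $f$.
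We use the following without mention: if $\delta_K\le\delta_L$, and $z\in K\cap L$ has size $\le\aleph_1$, then $z\cap K\s L$.
This applies to $z=H_{\omega_1}$, and shows that $K\cap L\cap\omega_2$ is an initial segment of $K\cap\omega_2$.
For $|W|=\aleph_1$, we write $W(\xi)$ for $W\cap K$, where $K$ is any model of height $\xi$ with $W\in K$.

Let $\nu(K,L)=\min((K\cap\omega_2)\setminus L)$, if it exists. Isomorphic models are called \emph{twins}, and $\psi_{K,L}$ denotes the isomorphism.
By the requirement on $f$, $\psi_{K,L}$ fixes $K\cap L$ pointwise. If $K,L$ are twins with $K\cap\omega_2\ne L\cap\omega_2$, then $\psi_{K,L}$ moves $\nu(K,L)$ to $\nu(L,K)$ and fixes all smaller ordinals of $K$, so $\cf(\nu(K,L))=\omega_1$.

A \emph{node} is a triple $a=(\beta,\gamma,\iota)\in\omega_3\times\omega_2\times\omega_1$. We write $\st(a)=\beta$ and $\height(a)=\gamma$, and refer to ordinals below $\omega_3$ as \emph{stages}.

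\begin{definition} For $\nu<\omega_2$, a set $Y\s\omega_3$ is a \emph{$\nu$-set} if $\beta\mapsto k_\beta\cap\nu$ is injective on $Y$, $Y\cap\beta=e_\beta[\nu]$ for all $\beta\in Y$, and $Y$ is closed under countable suprema below $\sup(Y)$.

A model $K$ \emph{traps} a node $a$ if $\height(a)<\sup(K\cap\omega_2)$, and either $\st(a)\in K$, or $\st(a)$ lies in a $\nu$-set $Y\in K$ for some $\nu\in K$ with $\nu\le\height(a)$.
\end{definition}

\begin{lemma}\label{trap}
\begin{enumerate}
\item If $\delta_K\le\delta_L$, $\nu\in K\cap L$ and $Y\in L$ is a $\nu$-set, then $Y\cap K\s L$.
\item Suppose $\omega_1\s W\prec\fA$ and $|W|=\aleph_1$. Any two models of the same height that have $W$ as an element trap the same nodes of $W$.
\item Suppose $M,\tilde M$ are twins, $L\in M$ traps $a\in M\cap\tilde M$, and $\sigma\in L$ is $\le\st(a)$. Then $\psi_{M,\tilde M}(L)$ meets the interval $[\sigma,\st(a)]$.
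\end{enumerate}
\end{lemma}
\begin{proof} (1) If $\beta\in Y\cap K$, then $k_\beta\cap\nu\in L$, and $\beta$ is definable from it, $\nu$ and $Y$.

(2) Two such models $K,L$ have the same trace on the closure of $W\cap\omega_3$. Suppose that $K$ traps $a\in W$ through a $\nu$-set $Y$, and $\st(a)\notin K$.
Then $\theta=\min(K\setminus\st(a))$ has cofinality $\omega_1$, and is a limit point of both $W$ and $Y$. So $\theta,\nu\in L$.
Two $\nu$-sets cofinal in $\theta$ meet cofinally, and hence are equal. Thus $Y\cap\theta\in L$.

(3) Let $\beta=\st(a)$. If $\beta\in L$, we are done. Otherwise, let $Y\in L$ be a $\nu$-set witnessing the trapping.
Then $\nu\in M\cap\tilde M$, so $\min(Y\setminus\sigma)\in L\cap e_\beta[\nu]\s\tilde M$. This ordinal is fixed by the isomorphism.
\end{proof}

\begin{lemma}\label{cover} Let $M,Q$ be models with $\delta_M\le\delta_Q$.
\begin{enumerate}
\item If $\nu=\nu(M,Q)$ has cofinality $\omega_1$, and $m$ is below both $\sup(M\cap\omega_3)$ and $\sup(Q\cap\omega_3)$, then there is a $\nu$-set $Y\in M$ with $M\cap Q\cap m\s Y\cap M\s Q$.
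\item If $M,Q$ are twins and $K\in Q$ is countable, then $K\cap M\cap\omega_3\in M$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) Note that $M\cap Q\cap\beta=M\cap e_\beta[\nu]$ for all $\beta\in M\cap Q\cap\omega_3$.
If some such $\beta$ is $\ge m$, let $Y=e_\beta[\nu]$. Otherwise, let $\sigma=\sup(M\cap Q\cap\omega_3)$, $\sigma_M=\min(M\setminus\sigma)$ and $\sigma_Q=\min(Q\setminus\sigma)$.
Then $C_{\sigma_M}\cap\sigma=C_\sigma=C_{\sigma_Q}\cap\sigma$. Let $Y$ be the union of the sets $e_\beta[\nu]$, for $\beta$ among the first $\nu$ elements of $C_{\sigma_M}$.
Those $\beta$ that lie in $M$ also lie in $Q$. They are cofinal in $\sigma$, since the next point of $C_\sigma$ above a member of $M\cap Q$ belongs to $M\cap Q$, and so does its index.

In both cases, $Y\cap M$ is an initial segment of $M\cap Q\cap\omega_3$ that covers $M\cap Q\cap m$. By elementarity, $Y$ satisfies the first two requirements of a $\nu$-set.
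If $y\in M$ is a countable subset of $Y$ with $\sup(y)<\beta\in Y\cap M$, then $y\s e_\beta[\nu']$ for some $\nu'\in M\cap\nu$. By $\ch$, $y\in Q$, and hence $\sup(y)\in Y$.

(2) Let $\bar K=\psi_{Q,M}(K)$, so that $K\cap M=\bar K\cap Q$. If $M\cap\omega_2=Q\cap\omega_2$, then $K\cap M\cap\omega_3$ is an initial segment of $\bar K\cap\omega_3$.
Otherwise, it equals $\bar K\cap Y$, where $Y$ is given by (1) for $m=\sup(K\cap M\cap\omega_3)+1$.
\end{proof}

\begin{lemma}\label{compact} Let $T$ be a disjoint union of finitely many $\aleph_2$-Aronszajn trees, and let $k<\omega$.
Let $Z$ be a family of finite subsets of $T$ such that for every $\gamma<\omega_2$, some member of $Z$ is disjoint from $T\rs\gamma$.
Then there is a finite $Z_0\s Z$ such that the union of any $k$ chains of $T$ misses some member of $Z_0$.
\end{lemma}
\begin{proof} Otherwise, by propositional compactness, there are $k$ chains whose union meets every member of $Z$. One of them has size $\aleph_2$.
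\end{proof}

\section{The iteration}\label{secforcing}

By recursion on $\alpha<\omega_3$, we define a poset $\PP_\alpha\s H_{\omega_3}$, an expansion $\fB_\alpha$ of $\fA$,
a $\PP_\alpha$-name $\dot T_\alpha$ for a tree whose $\gamma^{\text{th}}$ level is $\{\alpha\}\times\{\gamma\}\times\omega_1$,
and names $\dot B^\alpha_{\vartheta,j}$, for $\vartheta<\omega_2$ and $j<\omega_1$, each forced to be empty or a cofinal branch of $\dot T_\alpha\rs\vartheta$.
Suppose that this has been done below $\alpha$.

\subsection{Conditions}

\begin{definition} A \emph{tower} $t$ over a finite set $h\s\omega_1\setminus\{0\}$ consists of an ordinal $m_t\le\alpha$, its \emph{cap},
and, for each $\xi$ in a nonempty final segment of $h$, a model $t(\xi)$ of height $\xi$ and an ordinal $\mu_t(\xi)\in t(\xi)\cap\omega_3$. Write
$$\act_t(\xi)=t(\xi)\cap\min\{m_t,\mu_t(\xi)\}.$$
We require that the models form an $\in$-chain, that $m_t<\sup(t(\xi)\cap\omega_3)$, and that $t(\xi)\prec\fB_\beta$ for all $\beta\in\act_t(\xi)$.
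\end{definition}

\begin{definition} Let $a$ be a node with $\st(a)=\beta<\alpha$ and $\height(a)=\gamma$.
\begin{itemize}
\item $t$ \emph{watches} $a$ at $\eta$ if $t(\eta)$ traps $a$ and $\beta<\min\{m_t,\mu_t(\eta)\}$.
\item $t$ \emph{fences} $a$ at $\xi$ if $\beta\in\act_t(\xi)$, $\gamma\notin t(\xi)$, $\gamma<\sup(t(\xi)\cap\omega_2)$ and $t(\xi)\cap\gamma\s g_\gamma[\xi]$.
\item Let $Q$ be a model with $\gamma<\vartheta=\min(Q\setminus\gamma)<\omega_2$. In $V^{\PP_\beta}$, $a$ \emph{departs from $Q$ via $j$} if $j<\delta_Q$,
and $B^\beta_{\vartheta,j}$ contains the predecessors of $a$ on all levels in $Q\cap\vartheta$, but does not contain $a$.
It \emph{departs from $Q$} if it does so via some $j$.
\end{itemize}
\end{definition}
As $Q\cap\vartheta=g_\vartheta[\delta_Q]$, the last notion depends on $Q$ only through $\vartheta$ and $\delta_Q$.
If $t$ fences $a$ at $\xi$, and $P$ is a twin of $Q=t(\xi)$ with $a\in P$, then $\nu(P,Q)\le\gamma<\nu(Q,P)=\vartheta$.
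If, moreover, $a\in M\s P$ for a model $M$, then $\nu(M,Q)\le\gamma$ has cofinality $\omega_1$, and $\vartheta=\min(Q\setminus\nu(M,Q))$.

A \emph{configuration} $p$ consists of a finite set $h_p$ of heights, finitely many towers over $h_p$, a finite set $F_p\s H_{\omega_3}$, and a finite set $A_p$ of nodes, called \emph{items}.
A node $a$ is \emph{present at $\eta$} if $a\in u(\eta)$ and $\st(a)\in\act_u(\eta)$ for some tower $u$, or if $a\in A_p$ and $\eta=0$.
To obtain $p\rs\beta$, lower to $\beta$ all caps above $\beta$, and delete the items of stage $\ge\beta$.

\begin{definition} $\PP_\alpha$ consists of the configurations $p=p\rs\alpha$ satisfying the following.
\begin{itemize}
\item[(R1)] If the towers $t,u$ are defined at $\xi$, then $t(\xi)$ and $u(\xi)$ are twins, and $\act_u(\xi)\cap t(\xi)\cap m_t\s\act_t(\xi)$.
\item[(R2)] If $a$ is present at $\eta_0$, $t$ watches $a$ at $\eta$, and $a\notin t(\max\{\eta,\eta_0\})$, then $t$ fences $a$ at some $\xi\ge\max\{\eta,\eta_0\}$.
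\item[(R3)] If $a$ is an item, then $\xi$ in (R2) can be chosen so that $p\rs\st(a)$ is a condition forcing that $a$ departs from $t(\xi)$.
\end{itemize}
In (R2), we call $(t,a,\eta,\eta_0)$ an \emph{instance}, and $\xi$ a \emph{witness}.

We let $q\le p$ if $h_q\supseteq h_p$, $F_q\supseteq F_p$, $A_q\supseteq A_p$, and every tower $t$ of $p$ has a \emph{refinement} $t'$ in $q$. This means that $m_{t'}\ge m_t$,
$t'$ starts at the same height as $t$, $t'$ and $\mu_{t'}$ agree with $t$ and $\mu_t$ on $h_p$, and whenever $t'$ is defined at $\xi$ and $\xi^+=\min(h_p\setminus\xi)$ exists,
$$F_p\cap t(\xi^+)\s t'(\xi)\quad\text{and}\quad\mu_{t'}(\xi)\le\mu_t(\xi^+).$$
\end{definition}
The relation $\le$ is transitive, and $p\mapsto p\rs\beta$ is an order-preserving map from $\PP_\alpha$ to $\PP_\beta\s\PP_\alpha$ with $p\le p\rs\beta$.
We say that $M$ is \emph{active} in $p\in\PP_\alpha$ if $p$ has a tower $t$ with $t(\delta_M)=M$ and $\mu_t(\delta_M)\ge m_t=\alpha$.

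Let $\fB^0_\alpha$ be the expansion of $\fA$ by a constant for $\alpha$, the satisfaction relation of $\fA$, the relation $\{(\beta,\varphi,x)\mid\beta<\alpha,\ \fB_\beta\models\varphi(x)\}$, and $\PP_\alpha$.
Let $\fB_\alpha^{k+1}$ be the expansion of $\fB^k_\alpha$ by its satisfaction relation, and let $\fB_\alpha=\fB_\alpha^3$.
If $K\prec\fB^0_\alpha$, then $K\prec\fB_\beta$ for all $\beta\in K\cap\alpha$.
An \emph{$\alpha$-root} is an $N\prec\fB^2_\alpha$ of size $\aleph_1$ that is closed under $\omega$-sequences.

Let $\dot T_\alpha$ name the interpretation of $\Phi(\alpha)$, relabeled by nodes of stage $\alpha$, if this is an $\aleph_2$-Aronszajn tree with levels $\{\gamma\}\times\omega_1$.
Otherwise, let it name a fixed special such tree from $V$, which exists by $\ch$.

\begin{theorem}\label{induction} For every $\alpha<\omega_3$:
\begin{enumerate}
\item[(a)] $\PP_\alpha$ has the $\aleph_2$-cc;
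\item[(b)] if $M\prec\fB^1_\alpha$ is active in $p\in\PP_\alpha$, then $p$ is $(M,\PP_\alpha)$-generic;
\item[(c)] if $N$ is an $\alpha$-root and $G\s\PP_\alpha$ is generic, then every cofinal branch of $T_\alpha\rs(N\cap\omega_2)$ in $V[G]$ belongs to $V[G\cap N]$.
\end{enumerate}
\end{theorem}

This is proved along with the recursion, whose step we can now complete.
A \emph{code over $N$} is an infinitary propositional formula, lying in $H_{\omega_3}$, whose atoms are the statements ``$q\in\dot G$'' for conditions $q\in N$.
By (a), every element of the complete subalgebra generated by $\PP_\alpha\cap N$ is the value of a code.
Take the least continuous chain $\langle N^\alpha_\vartheta\mid\vartheta<\omega_2\rangle$ that covers $\omega_2$ and whose successor members are $\alpha$-roots.
If $\cf(\vartheta)=\omega_1$ and $N^\alpha_\vartheta\cap\omega_2=\vartheta$, then $N^\alpha_\vartheta$ is an $\alpha$-root.
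In this case, by (a) and (c), there is a list $\langle\dot B^\alpha_{\vartheta,j}\mid j<\omega_1\rangle$ that is forced to include $x_\downarrow$ for every $x$ on level $\vartheta$,
and in which each name is given by a function from nodes to codes over $N^\alpha_\vartheta$. (If the set so described is not a cofinal branch, we read it as empty.)
Take the least such list. For other $\vartheta$, all $\dot B^\alpha_{\vartheta,j}$ are empty. These objects are definable in $\fB_\alpha$, uniformly in $\alpha$.

Each added predicate is determined from the earlier ones by a first-order recursion.
Hence, by induction, if $K\prec\fB^k_\beta$ and $L\prec\fB^k_{\beta'}$ are twins with $\psi_{K,L}(\beta)=\beta'$, then $\psi_{K,L}$ preserves the added predicates.
In particular, it maps the models $K'\in K$ with $K'\prec\fB^k_\beta$ to elementary submodels of $\fB^k_{\beta'}$.

Note that by (b), if $t$ is a tower of $p$ and $\beta\in\act_t(\xi)$, then $p\rs\beta$ is $(t(\xi),\PP_\beta)$-generic.

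\begin{lemma}\label{sym} Assume Theorem~\ref{induction} for $\beta$. Let $G\s\PP_\beta$ be generic over $V$ and over the twins $P,Q\prec\fB_\beta$. Let $\nu=\nu(P,Q)$ and $\nu'=\nu(Q,P)$.
\begin{enumerate}
\item For all $j<\delta_P$, the sets $B^\beta_{\nu,j}$ and $B^\beta_{\nu',j}$ agree on all levels in $P\cap\nu$.
\item If $a\in P\cap T_\beta$, $\nu\le\height(a)<\nu'$ and $a\notin B^\beta_{\nu',j}$ for all $j<\delta_P$, then $a$ departs from $Q$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) Both $\nu$ and $\nu'$ have cofinality $\omega_1$, and lie in every club of $\omega_2$ that belongs to $P\cap Q$.
By continuity, $P\cap N^\beta_\nu=Q\cap N^\beta_{\nu'}$, so $\psi=\psi_{P,Q}$ fixes this set.
By induction on rank, using genericity over $P$ and $Q$, a code $c\in P$ over $N^\beta_\nu$ is true iff $\psi(c)$ is true.
The nodes of $P$ on levels below $\nu$ are fixed by $\psi$, and are the nodes of $Q$ on levels below $\nu'$. Now use the elementarity of $P[G]$ and $Q[G]$.

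(2) The node $x\le a$ on level $\nu$ is in $P$, so $x_\downarrow=B^\beta_{\nu,j}$ for some $j<\delta_P$. Apply (1).
\end{proof}

\subsection{Systems}
Let $N$ be empty, or a $\beta$-root for some $\beta$.
A finite sequence $\vec\gamma=\langle\gamma_i\mid i<n\rangle$ of stages is a \emph{cut} if its terms are all equal, or if none of them is in $N$ and $N\cap\gamma_i$ does not depend on $i$.
If $N=\emptyset$, we allow only $n=1$.

\begin{definition} A \emph{system} with cut $\vec\gamma$ is a sequence $\bp=\langle p_i\mid i<n\rangle$ of configurations $p_i=p_i\rs\gamma_i$, its \emph{sides}, that have the same heights and the same items in $N$,
and that satisfy (R1)--(R3) with the following additions:
\begin{itemize}
\item (R1) applies also to towers of different sides, where the inclusion is required for stages in $N$;
\item a node of $N$ that is present on one side counts as present, at the same height, on all sides.
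\end{itemize}
If (R3) is waived, we speak of a \emph{presystem}. The systems with cut $\vec\gamma$ form a poset $\Sy_{\vec\gamma}$. The ordering, restrictions and unions are defined side by side.
\end{definition}
Whenever an argument below compares different sides, it is understood to concern only stages and nodes in $N$.

A presystem is \emph{tidy} if, whenever $a$ is present at $\eta_0<\xi$ on the side of a tower $t$ and $a\in t(\xi)$, the node $a$ lies in a countable member of $F\cap t(\xi)$.
Every presystem can be made tidy by adding to $F$ the singletons of the items, and the sets $\psi_{u(\xi),t(\xi)}(u(\eta))$ for $\eta<\xi$.
The point of this notion, and of the definition of refinement, is the following immediate observation.
\begin{itemize}
\item[$(*)$] Let $t'$ refine a tower $t$ of a tidy presystem, in which $a$ is present at $\eta_0$, where $\st(a)<m_t$. Suppose that $t'$ watches $a$ at $\eta$, and $a\notin t'(\max\{\eta,\eta_0\})$.
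If $\eta^+$ is the least old height $\ge\eta$, then $(t,a,\eta^+,\eta_0)$ is an old instance. Its witnesses serve for $(t',a,\eta,\eta_0)$.
\end{itemize}

A system is \emph{prepared, with top $P$}, if it is tidy, all sides have the same $F$, side $i$ has a tower of cap $\gamma_i$, every tower $t$ ends in $P$ with $\mu_t(\delta_P)\ge m_t$,
and $P$ contains $N$ and all other constituents of the system. Every system extends to a prepared one with the same items: make it tidy, and add a sufficiently elementary model $P$ on top.

\begin{lemma}\label{lift} Let $\bp$ be a tidy presystem, and let $\bq\le\bp\rs\vec\gamma$ be a presystem with cut $\vec\gamma$. Suppose that the last model of each tower of $p_i$ contains $\gamma_i$.
Then there is a presystem below $\bp$ and $\bq$, the \emph{lift of $\bp$ over $\bq$}, such that on side $i$:
\begin{itemize}
\item at stages $<\gamma_i$, each tower behaves as a tower of $\bq$;
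\item at stages $\ge\gamma_i$, the active stages and present nodes are those of $\bp$, and every instance reduces by $(*)$ to an instance of $\bp$.
\end{itemize}
If $\bp$ and $\bq$ are systems, then so is the lift.
\end{lemma}
\begin{proof} Add to $\bq$ the items of $\bp$. For each tower $t$ of $p_i$ with $m_t>\gamma_i$, take a refinement $t'$ in $q_i$ of its restriction, and add a tower with the models of $t'$ and the cap $m_t$.
At old heights it retains $\mu_t$. At a new height $\xi$, it gets the value $\min\{\mu_{t'}(\xi),\min(t'(\xi)\setminus\gamma_i)\}$.
Thus no stage $\ge\gamma_i$ is active at a new height, and no node of such a stage is watched above the old heights.
This gives the two bullets, and hence (R1) and (R2). Clause (R3) follows by induction on the stage of the item.
\end{proof}

In particular, the conditions $p\in\PP_\alpha$ for which $p\rs\beta$ is a reduction of $p$ are dense, so $\PP_\beta$ is a complete suborder of $\PP_\alpha$.

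\begin{lemma}\label{splice} Let $t,u$ be towers on one side of a presystem, with $t(\xi)=u(\xi)$ and $m_t\le\min\{m_u,\mu_u(\xi)\}$.
Adding the tower of cap $m_t$ that follows $t$ below $\xi$, and follows $u$ from $\xi$ on, results in a presystem.
\end{lemma}
\begin{proof} Only an instance $(\cdot,a,\eta,\eta_0)$ for the new tower needs checking. If $\eta,\eta_0<\xi$ and $a\in t(\xi)$, then the witness for $t$ is below $\xi$.
Otherwise, $(u,a,\max\{\eta,\xi\},\eta_0)$ is an instance, and its witness serves.
\end{proof}

\subsection{Proof of Theorem~\ref{main}} Let $G$ be generic for $\bigcup_{\alpha<\omega_3}\PP_\alpha$. By Theorem~\ref{induction}(a), this poset has the $\aleph_2$-cc,
so every subset of $\omega_2$ in $V[G]$ has a $\PP_\alpha$-name in $H_{\omega_3}$ for some $\alpha$. By (b), $\omega_1$ is preserved. So all cofinalities are preserved.

Let $T\in V[G]$ be an $\aleph_2$-Aronszajn tree. Its countable levels are bounded, so after removing an initial segment, we may assume that its levels are the sets $\{\gamma\}\times\omega_1$.
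By the choice of $\Phi$, we may identify $T$ with some $T_\beta$. Let $A$ be the set of items of stage $\beta$ that occur in $G$.
A node lying above all models of a condition is not watched, and can be added as an item. So $|A|=\aleph_2$.

Let $x\in T$. By density, some $p\in G$ has a tower $t$ and a height $\eta$ with $x\in t(\eta)$ and $\beta\in\act_t(\eta)$.
Suppose that $a\in(A\cap x_\downarrow)\setminus t(\eta)$. By (R3), $a$ departs, via some $j$, from a model $Q\supseteq t(\eta)$ over which $G\cap\PP_\beta$ is generic.
Let $\vartheta=\min(Q\setminus\height(a))$. Then $B^\beta_{\vartheta,j}$ agrees with $x_\downarrow$ on all levels in $Q\cap\vartheta$, and hence, by elementarity, on all levels below $\vartheta$.
So $a\in B^\beta_{\vartheta,j}$, which is a contradiction.

Thus every $A\cap x_\downarrow$ is countable. As a tree in its own right, $A$ has height $\le\omega_1$, so one of its levels is an antichain of size $\aleph_2$.\qed

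\section{The chain condition}\label{seccc}

From now on, fix $\alpha<\omega_3$, and assume Theorem~\ref{induction} for all $\beta<\alpha$. Given $N$, we say that a cut $\vec\gamma$ is \emph{good} if:
\begin{itemize}
\item $\Sy_{\vec\gamma}$ has the $\aleph_2$-cc;
\item the $i^{\text{th}}$ sides of a generic $\bG\s\Sy_{\vec\gamma}$ generate a generic $G_i\s\PP_{\gamma_i}$, and $\bG$ consists of all systems whose sides lie in these filters;
\item every $\aleph_2$-Aronszajn tree of $V[G_i]$ remains without a cofinal branch in $V[\bG]$.
\end{itemize}
For $N=\emptyset$, this is just the chain condition.

Let $P_0,\dots,P_k$ be twins, any two of which meet in the same set $R\ni N$, such that the sets $(P_l\cap\omega_2)\setminus R$ are nonempty and each lies below the next.
Prepared systems $\bp^0,\dots,\bp^k$ with these tops are \emph{aligned} if they have the same heights, items in $R$ and $F\cap R$,
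if (R1) holds between them for stages in $R$, and if each of them is tidy and satisfies (R2) also for the nodes of $R$ that are present in the others.
This is automatic if they are images of one another under the isomorphisms.

\begin{lemma}\label{twin} Let $\bp^0,\dots,\bp^k$ be aligned.
\begin{enumerate}
\item Their union is a tidy presystem. If a tower $t$ of $\bp^l$ watches a node $a\in P_{l'}\setminus R$ with $l'\ne l$, then $\st(a)\in R$, $l'<l$, and $t$ fences $a$ at the top.
\item If no item has its stage in $R$, then the union is a system.
\item Otherwise, let $\beta<\alpha$ be the largest stage in $R$ of an item. Suppose that $\bq$ extends all $\bp^l\rs\beta$, and forces that whenever $l'<l$,
no item of stage $\beta$ in $P_{l'}\setminus R$ lies on $B^\beta_{\nu(P_l,P_{l'}),j}$ for $j<\delta_{P_l}$. Then $\bp^0,\dots,\bp^k$ have a common extension.
\end{enumerate}
\end{lemma}
\begin{proof} (1) Suppose that $t$ watches such an $a$. Then $\height(a)<\sup(P_l\cap\omega_2)$, so $\height(a)\in R$ or $l'<l$. Either way, every $\nu\le\height(a)$ in $P_l$ is in $R$.
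By Lemma~\ref{trap}(1), $\st(a)\in R$. As $a\notin R$, it follows that $\height(a)\notin R$, so $l'<l$ and $P_l\cap\height(a)\s P_{l'}$. Thus $t$ fences $a$ at the top.
All other requirements hold by alignment.

(2) By (1), there is no new instance involving an item.

(3) Take the lift of the union over $\bq$. At stages $\ge\beta$, the only instances for items that do not reduce to a single $\bp^l$ are those described in (1), at stage $\beta$.
For these, (R3) holds by Lemma~\ref{sym}(2).
\end{proof}

The hypothesis of (3) is met using the following remark. Let $\sigma=\sup(R\cap\omega_2)$.
If the filter is generic over $P_l$, then distinct branches among those mentioned in (3) differ on a level in $R$. So at most one of them passes through any given node on level $\sigma$.

\begin{lemma}\label{select} Let $\langle P_\zeta\mid\zeta<\omega_2\rangle$ be twins. For $l\le k$, let $\bp^l_\zeta$ be prepared systems with top $P_\zeta$ that correspond under the isomorphisms,
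such that $\bp^0_{\zeta_0},\dots,\bp^k_{\zeta_k}$ are aligned over $R$ whenever $\zeta_0<\dots<\zeta_k$. Let $\beta$ be as in Lemma~\ref{twin}(3), and suppose that the cut of the restrictions to $\beta$ is good.

If for some generic $\bG$, each set $I_l=\{\zeta\mid\bp^l_\zeta\rs\beta\in\bG\}$ has size $\aleph_2$, then there are arbitrarily large $\zeta_0<\dots<\zeta_k$ for which the systems $\bp^l_{\zeta_l}$ have a common extension.
\end{lemma}
\begin{proof} Work in $V[\bG]$. Let $z^l_\zeta$ be the set of items of stage $\beta$ of $\bp^l_\zeta$ outside $R$, each regarded in the tree of its own side, and let $d$ bound the sizes of these sets.
Shrink $I_l$ so that the predecessors on level $\sigma$ of the members of $z^l_\zeta$ do not depend on $\zeta$.
By Lemma~\ref{compact}, for $kd$ chains, choose finite sets $Z_l\s I_l$, above any given bound, with $Z_0<\dots<Z_k$.
Now pick $\zeta_k\in Z_k$, then $\zeta_{k-1}\in Z_{k-1}$, and so on, each time avoiding the at most $kd$ relevant branches of the models already picked. Apply Lemma~\ref{twin}(3).
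\end{proof}

\begin{lemma}\label{cc} Let $\vec\gamma$ be a cut with maximum $\le\alpha$. If all cuts with a smaller maximum are good, then $\Sy_{\vec\gamma}$ has the $\aleph_2$-cc. In particular, Theorem~\ref{induction}(a) holds for $\alpha$.
\end{lemma}
\begin{proof} Given $\aleph_2$ systems, extend them to prepared systems $\bp_\zeta$ with tops $P_\zeta\ni\zeta$.
By $\ch$, we may assume that the tops form a $\Delta$-system of twins, and that any two of the systems correspond under the isomorphism and are aligned.
If Lemma~\ref{twin}(2) does not apply, then by the chain condition at $\beta$, some generic filter contains $\aleph_2$ of the $\bp_\zeta\rs\beta$. Apply Lemma~\ref{select} with $k=1$.
\end{proof}

\section{Generic conditions}\label{secgeneric}

In this section, we fix $N$, and assume that all cuts with maximum $\le\alpha$ are good. For $N=\emptyset$ this holds by Lemma~\ref{cc}, so the next theorem yields Theorem~\ref{induction}(b).

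\begin{theorem}\label{generic} Let $\vec\alpha$ be a cut with maximum $\bar\alpha\le\alpha$, and let $M\prec\fB^1_{\bar\alpha}$ be a model containing $N$ and $\vec\alpha$.
If $M$ is active on every side of $\bp\in\Sy_{\vec\alpha}$, then $\bp$ is $(M,\Sy_{\vec\alpha})$-generic.
\end{theorem}

The proof is by induction on $\bar\alpha$, and takes up the whole section. We shall build a member of $M$ compatible with $\bp$, one height at a time, extending $\bp$ along the way.

Write $\delta=\delta_M$, and call a height \emph{low} if it is below $\delta$. All cuts considered have maximum $\le\bar\alpha$.
A \emph{target} is a system in which $M$ is active on every side; we write $b_i$ for a tower witnessing this on side $i$. For a tower $t$ of a target that is defined at $\delta$, let $\psi_t=\psi_{M,t(\delta)}$.
A \emph{hull} is a $W\in M$ of size $\aleph_1$, closed under $\omega$-sequences, with $N\in W\prec\fB^0_{\bar\alpha}$. Let $M^*$ be the union of all hulls.
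By the chain condition, every generic filter is generic over every hull.

\subsection{Moving into a hull}

\begin{lemma}\label{norm} Let $\vec\gamma,z\in M^*$, and let $\bp\in\Sy_{\vec\gamma}$ be a target extending $\bu\in M^*$. There are a hull $W\ni z$ and systems $\rr\le\bp$ and $\bs\le\bu$ in $\Sy_{\vec\gamma}$, with $\bs\in W$, such that:
\begin{enumerate}
\item $\rr$ and $\bs$ have the same heights and the same items in $M$, and their union is a presystem;
\item $\bs$ has a tower defined at $\delta$, and the last model of each tower of $\bs$ covers $W(\xi)$, where $\xi$ is the last height;
\item every instance for the tower $b_i$ of $r_i$ and an item $a$ of $s_i$ has a witness $\xi$ for which there is $j$ such that $s_i\rs\st(a)$ forces that $a$ departs from $b_i(\xi)$ via $j$.
\end{enumerate}
\end{lemma}
\begin{proof} By induction on $\max\vec\gamma$. Take a hull $W$ containing $\vec\gamma,z,\bu$ and the items of $\bp$ that lie in $M$.
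We may assume that $\bp$ is prepared, with top $P\ni W,z,\bu$. Let $R=P\cap W$, so that $R\in W$.
By a \emph{copy} we mean a system that is the image of $\bp$ under the isomorphism onto a twin of $P$ covering $R$. The class of copies is definable from parameters in $W$.
So there are copies $\bp'\in W$. Each of them extends $\bu$, and is aligned with $\bp$ as the lower of the two.
If no item has its stage in $R$, then by Lemma~\ref{twin}(1), we may take $\rr=\bp$ and $\bs=\bp'$.

Otherwise, let $\beta$ be the largest such stage, and take a generic $\bG$ containing $\bp\rs\beta$.
Consider the copies $\bp'$ with $\bp'\rs\beta\in\bG$ whose items of stage $\beta$ outside $R$ have the same predecessors on level $\sup(R\cap\omega_2)$ as those of $\bp$.
As $\bp$ is one of them, and $W[\bG]$ is elementary, these items occur arbitrarily high. Lemma~\ref{compact}, applied in $W[\bG]$, gives such a copy $\bp'\in W$ that avoids the branches of $P$, as in Lemma~\ref{twin}(3).
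By Lemma~\ref{sym}(2), and by (R3) for the items in $R$, each instance for $b_i$ and an item of $p_i'$ of stage $\beta$ has a witness at which departure holds in $V[\bG]$.
The parameters of these finitely many statements lie in $M^*$. So some $\bu'\in\bG\cap M^*$ extends $\bp'\rs\beta$ and forces them, with specific indices $j$.

Apply the induction hypothesis to $\bu'$, the parameter $(z,\bp')$, and a common extension of $\bp\rs\beta$ and $\bu'$. This gives a hull and systems $\rr',\bs'$.
Let $\rr$ be the lift of $\bp$ over $\rr'$, and let $\bs$ be the lift of $\bp'$ over $\bs'$. Then $\rr\cup\bs$ is the lift of $\bp\cup\bp'$ over $\rr'\cup\bs'$, which gives (1). Clause (2) is inherited from $\bs'$.
Clause (3) holds below $\beta$ by the induction hypothesis, at $\beta$ by the choice of $\bu'$, and vacuously above $\beta$.
\end{proof}

\subsection{Sketches and states} For the rest of this section, cuts belong to $M$.

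\begin{definition} A \emph{sketch} in a hull $W$ is a system $\bs\in\Sy_{\vec\gamma}\cap W$ with the following additional data.
A final segment of its heights is declared \emph{open}, and the others are \emph{closed}. For each open $\xi$, there are ordinals $\sigma_{i,\xi}\le\gamma_i$ and $\varepsilon_\xi\le\bar\alpha$
in the closure of $W\cap\omega_3$, such that $\sigma_{i,\xi}\le\varepsilon_\xi$, and $N\cap\sigma_{i,\xi}$ does not depend on $i$.

A \emph{frame} for $\bs$ assigns to each open $\xi$ a twin $L_\xi$ of the models of $\bs$ of height $\xi$, which contains $W$ and these ordinals, and satisfies $L_\xi\prec\fB_\beta$ for all $\beta\in L_\xi\cap\varepsilon_\xi$.
The frame is \emph{above $v$} if $v$ belongs to every $L_\xi$. The \emph{anchor} $c_i$ has the models $L_\xi$, the values $\mu_{c_i}(\xi)=\sigma_{i,\xi}$ and the cap $\gamma_i$.
We treat it as a tower on side $i$, although its models need not form a chain. We require that a frame exists, and that:
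\begin{itemize}
\item[(S1)] after adding the anchors to $\bs$, (R1)--(R3) hold for stages and nodes in $W$, the departures being forced by restrictions of $\bs$;
\item[(S2)] if some height is open, then $\bs$ has a tower defined at all open heights, and the last model of each tower covers $W(\xi)$, where $\xi$ is the last height.
\end{itemize}
A system $\bq\le\bs$ \emph{realizes $\bs$ above $v$} if there is a frame above $v$ such that for all $i$ and all open $\xi$, $q_i$ has a tower $t$ of cap $\gamma_i$ with $t(\xi)=L_\xi$ and $\mu_t(\xi)\ge\sigma_{i,\xi}$.
\end{definition}
By Lemma~\ref{trap}(2), the behavior of the anchors on nodes of $W$ does not depend on the frame. When a sketch is restricted to a smaller cut, the ordinals $\sigma_{i,\xi}$ are lowered accordingly, and $\varepsilon_\xi$ is kept.

Let $D\in M$ be a set of sketches with the same hull, cut, closed heights, and number of open heights. We say that $D$ is \emph{large} if for every $v\in H_{\omega_3}$, some member of $D$ has a frame above $v$.
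By elementarity, it suffices to check this for $v\in M$. For $v\in M$, the members of a large set that have a frame above $v$ form a large set.

\begin{lemma}\label{fodor} Let $D$ be large, with at least one open height.
\begin{enumerate}
\item Let $\pi:D\to E$ be in $M$, with $|E|\le\aleph_1$. If $\pi(\bs)$ belongs to all models of every frame for $\bs$ above $E$, then $\pi$ is constant on a large set. This applies whenever $E$ is countable.
\item For every $v\in M$, there are a model $L\in M$ with $v\in L$, and ordinals $\sigma_i$, such that the following set becomes large upon closing the height $\delta_L$:
the set of $\bs\in D$ that have a frame starting with $L$, and satisfy $\sigma_{i,\delta_L}=\sigma_i$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) Otherwise, choose for each $e\in E$ a witness $v_e$ that $\pi^{-1}\{e\}$ is not large. A frame for $\bs$ above $\langle v_e\mid e\in E\rangle$ is then above $v_{\pi(\bs)}$, which is a contradiction.

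(2) We may assume that all members of $D$ have a frame above $v$. Let $\pi(\bs)$ consist of the first open height, the ordinals attached to it, and the transitive collapse of the models of that height.
By (S2), this belongs to all the later models of any frame. The argument of (1) gives a fiber of $\pi$ in $M$ that is large after closing the first open height.
Let $L\in M$ be the first model of a frame above $v$ for some member of the fiber. It can serve as the first model for every member.
\end{proof}

\begin{definition} A \emph{state} consists of a target $\bp$, a large set $D$ with the same cut whose closed heights are the low heights of $\bp$, and a finite list $\beta_1,\dots,\beta_k\in M$ of \emph{bounds}.
In addition, a function in $M$ assigns to each $\bs\in D$ a list of $k$ \emph{tasks}. The $l^{\text{th}}$ task is a tuple $(i,a,\xi,j)$ in which $a$ is an item of $s_i$ of stage $<\beta_l$,
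the anchor $c_i$ fences $a$ at the open height $\xi$, and $s_i\rs\st(a)$ forces that $a$ departs from $L_\xi$ via $j$. We require the following, for all $\bs\in D\cap M$.
\begin{itemize}
\item[(F1)] At closed heights, (R1) holds between the towers of $\bp$ and those of $\bs$.
\item[(F2)] The towers of $\bs$ satisfy (R2) for the nodes of $M\cap W$ that are present in $\bp$ below $\delta$.
\item[(F3)] Let $t$ be a tower of $p_i$ that starts below $\delta$, and let $t^{\bs}$ have the cap $m_t$, follow $t$ at the closed heights, and follow $c_i$ at the open ones.
Then $t^{\bs}$ satisfies (R2) for the nodes of $t(\delta)$ that are present in $\bs$ and are watched at a closed height.
\item[(F4)] For an item $a$ in (F2) or (F3), the witness can be chosen so that departure is forced by every common extension of $p_i\rs\st(a)$ and $s_i\rs\st(a)$.
\item[(F5)] Every item $a$ of $s_i$ is an item of $p_i$, or occurs in a task for side $i$, or is \emph{safe}. The last means that whenever a tower $t$ of $p_i$ fences $a$ at some $\xi\ge\delta$,
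every such common extension forces that $a\notin B^{\st(a)}_{\vartheta,j}$ for all $j<\xi$, where $\vartheta=\min(t(\xi)\setminus\height(a))$.
\end{itemize}
\end{definition}

\begin{lemma}\label{fresh} Let $\rr,\bs,W$ be given by Lemma~\ref{norm}, for a cut $\vec\gamma\in M$. Then $\bs$ can be made into a sketch whose open heights are those $\ge\delta$,
whose anchors behave on $W$ as the towers $b_i$ of $\rr$, and which has a frame of models covering $M$. Moreover, there is a state $(\rr,D)$ with $\bs\in D$, all of whose bounds equal $\max\vec\gamma$.
\end{lemma}
\begin{proof} Let $\sigma_{i,\xi}$ be the least ordinal in $b_i(\xi)$ that is above all members of $W\cap\act_{b_i}(\xi)$. Let $\varepsilon_\xi=\max_i\sigma_{i,\xi}$, and let $L_\xi=b_i(\xi)$ for an $i$ attaining the maximum.
If $\beta\in W\setminus b_i(\xi)$, then $W(\xi)\cap\beta$ is cofinal in $b_i(\xi)\cap\beta$. So for $\beta\in W\cap\gamma_i$, each of the statements $\beta<\sigma_{i,\xi}$ and $\beta<\mu_{b_i}(\xi)$
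is equivalent to $W(\xi)\cap(\beta+1)\s\act_{b_i}(\xi)$. The same holds with $N$ in place of $W$, so by (R1), $N\cap\sigma_{i,\xi}$ does not depend on $i$. Thus $\bs$ is a sketch.

Let $v\in M$ code the following finitely many objects.
\begin{itemize}
\item For each tower $t$ of $\rr\cup\bs$ and each low $\eta$: the model $\psi_t^{-1}(t(\eta))$, the set $t(\eta)\cap M\cap W\cap\omega_3$, and the initial segments of this set given by $m_t$ and $\mu_t(\eta)$. These lie in $M$ by Lemma~\ref{cover}(2).
\item The items in $M$.
\item For each tower $t$ of $\rr$ and each $\xi\ge\delta$ such that $\nu=\nu(M,t(\xi))$ has cofinality $\omega_1$: a pair $(\nu,Y)$, where $Y$ is given by Lemma~\ref{cover}(1) for $t(\xi)$ and $m_t$.
\end{itemize}
An item of $s_i$ outside $M$ that is trapped by $M$ is watched by $b_i$ at $\delta$, and Lemma~\ref{norm}(3) provides a task for it.
Any other item $a$ outside $M$ is \emph{unexposed}: there is no pair $(\nu,Y)$ as above with $\st(a)\in Y$ and $\nu\le\height(a)$.

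Let $D$ consist of the sketches $\bs'$ that share the following with $\bs$, where $\xi_0$ denotes the first open height. (For $\bs$ itself, $W(\xi_0)=M\cap W$.)
They have a frame above $v$. They have the same closed heights, and their towers have there the same isomorphism types, and the same traces on $W(\xi_0)\cap\omega_3$, cut in the same way by the caps and the values $\mu$.
They have the same items in $W(\xi_0)$, and the same number of open heights and of tasks, and their remaining items are unexposed. They satisfy (F2), which can be expressed using $v$.
Then $\bs\in D\in M$, so $D$ is large.

Let $\bs'\in D\cap M$. A stage common to low models of $\rr$ and $\bs'$ lies in $W(\xi_0)$, so (F1) is inherited from $\rr\cup\bs$. The items relevant to (F2) are items of $\bs'$.
For (F3) and (F4), let $a\in t(\delta)$ be present in $\bs'$ at $\eta_0$, and be watched by $t$ at a closed height $\eta$.

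\br Suppose that $\eta_0<\xi_0$ and $a\in W(\xi_0)$. Then the instance is an instance of $\rr\cup\bs$, and of $\rr$ if $a$ is an item. Its witnesses are low, since $a\in t(\delta)$.

\br Otherwise, $a\notin c_i(\max\{\xi_0,\eta_0\})$. The model $\psi_t^{-1}(t(\eta))$ traps $a$, and is a subset of $L_{\xi_0}$. As in $\bs$, we may also demand in the definition of $D$ that $W\cap\gamma_i\s\sigma_{i,\xi_0}$.
So $c_i$ watches $a$ at $\xi_0$, and (S1) gives a witness.

Finally, if a tower $t$ of $r_i$ fences a node $a\in M$ at some $\xi\ge\delta$, then the corresponding pair $(\nu,Y)$ exists, $\nu\le\height(a)$, and $\st(a)\in Y$. So the unexposed items of $\bs'$ are vacuously safe.
\end{proof}

\begin{lemma}\label{close} Let $(\bp,D)$ be a state with an open height, in which no task uses the first open height. Let $v\in M$.
Then there are $L\ni v$, $\sigma_i$ and a large set $D'$ as in Lemma~\ref{fodor}(2), and a target $\bp'\le\bp$, such that $(\bp',D')$ is a state with the same tasks,
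and $p_i'$ has a tower $t$ of cap $\gamma_i$ with $t(\delta_L)=L$ and $\mu_t(\delta_L)=\sigma_i$.
\end{lemma}
\begin{proof} We may assume that $b_i$ starts at $\delta$, by adding its final segment to $\bp$. Let $\mathcal T$ consist of the $b_i$ and the towers that start below $\delta$.
Enlarge $v$ so that $L$ contains $\vec\gamma$ and, for each $t\in\mathcal T$, the ordinal $\nu(M,t(\delta))$, if it exists, and the $\psi_t$-preimages of $\mu_t(\delta)$, of the low models of $t$, and of the items and members of $F$ that lie in $t(\delta)$.
Add the height $\xi=\delta_L$. For $t\in\mathcal T$ on side $i$, let $t(\xi)=\psi_t(L)$, and let $\mu_t(\xi)$ be the least $\beta\in t(\xi)$ such that
$$\beta\ge\min\{\sigma_i,\mu_t(\delta)\}\quad\text{or}\quad t(\xi)\not\prec\fB_\beta.$$
Keep also the original $b_i$. The result $\bp'$ refines $\bp$, and the extended $b_i$ is the required tower.

To verify (R1), let $\beta\in\act_u(\xi)\cap t(\xi)\cap m_t$. Then $\beta<\sigma_i$, and $\beta\in\act_t(\delta)$ by (R1) at $\delta$.
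The isomorphism $\psi_{u(\delta),t(\delta)}$ fixes $\beta$ and maps $u(\xi)$ to $t(\xi)$. So $t(\xi)\prec\fB_\beta$, and $\beta\in\act_t(\xi)$.

To verify (R2) and (R3), note that a node present or watched at $\xi$ is also present or watched at $\delta$. Also, by the choice of $L$, a node of $t(\delta)$ that is present at some $\eta_0\le\xi$ belongs to $t(\xi)$.
So replacing $\xi$ by $\delta$ turns each new instance into an old one.

It remains to check that we have a state. Let $t\in\mathcal T$ be on side $i$, and consider only stages below $m_t$, and stages and nodes in $M\cap t(\delta)\cap W$. These are fixed by $\psi_t$. We make three observations.
\begin{itemize}
\item A stage is in $\act_t(\xi)$ iff it is in $\act_{c_i}(\xi)$, by the argument given for (R1). Consequently, $t$ and $c_i$ fence the same nodes at $\xi$.
\item If $t$ watches $a$ at $\xi$, then so does $c_i$. Indeed, $L$ traps $a$, and if $\sigma_i\le\st(a)$, then Lemma~\ref{trap}(3) gives $\mu_t(\xi)\le\st(a)$.
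\item If $c_i$ fences $a$ at $\xi$, then $p_i\rs\st(a)$ forces that departure of $a$ from $L$ implies departure from $t(\xi)$.
Indeed, $\vartheta=\min(L\setminus\height(a))$ is either fixed by $\psi_t$, or equal to $\nu(M,t(\delta))$. In the latter case, apply Lemma~\ref{sym}(1) to $M$ and $t(\delta)$.
\end{itemize}
By these observations, the new cases of (F1)--(F4) follow from (S1), and a witness at $\xi$ that was provided by the anchor is now provided by $t$. Clause (F5) is unaffected.
\end{proof}

\subsection{Carrying out the tasks}

\begin{lemma}\label{resolve} For every state $(\bp,D)$ and every $v\in M$, there are $\bs\in D\cap M$ and a system $\bq\le\bp$, with the same cut, that realizes $\bs$ above $v$.
\end{lemma}
\begin{proof} By induction on the natural sum of the ordinals $\omega^{\beta_1},\dots,\omega^{\beta_k}$, and then on the number of open heights.

\br Suppose that there are no open heights, and hence no tasks. Take any $\bs\in D\cap M$. Let $\bq$ be the union of $\bp$ and $\bs$, where each tower of $s_i$ is continued along $b_i$ from $\delta$ on, keeping its cap.
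Clause (R1) follows from (F1). Consider an instance $(t,a,\eta,\eta_0)$, and note that the nodes present in $\bs$ are present in $\bp$ at $\delta$.

If $\eta,\eta_0<\delta$ and $a\in t(\delta)$, then the instance belongs to $\bp$, belongs to $\bs$, or is covered by (F2)--(F4); here we use that a node watched by a tower of $\bs$ lies in $W$.
Otherwise, we obtain an instance of $\bp$ by raising $\eta_0$ to $\delta$ if $a$ comes from $\bs$, and by replacing $t,\eta$ with $b_i,\max\{\eta,\delta\}$ if $t$ comes from $\bs$. Its witness serves.
This leaves (R3) for an item of $s_i$, not in $p_i$, that is fenced at some $\xi\ge\delta$. Such an item is safe, and Lemma~\ref{sym}(2) applies to $b_i(\xi)$ and $t(\xi)$.

\br Suppose that there are open heights. By Lemma~\ref{fodor}(1), we may assume that the same tasks use the first open height throughout $D$.
If there are none, apply Lemma~\ref{close} and the induction hypothesis.

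\br We are left with the case that, say, the first task $(i,a,\xi,j)$ uses the first open height. By Lemma~\ref{fodor}(1), we may assume that $i$, $j$, $\gamma=\st(a)$ and $\vartheta=\min(L_\xi\setminus\height(a))$ are constant on $D$.
So they belong to $M$. Say $i=0$. Define a cut $\vec\rho$ by $\rho_0=\gamma$, and for $i>0$,
$$\rho_i=\begin{cases}\gamma,&\text{if }\gamma\in N;\\ \sup(N\cap\gamma),&\text{otherwise.}\end{cases}$$
Since $\gamma<\sigma_{0,\xi}$, and $N\cap\sigma_{i,\xi}$ does not depend on $i$, we have $\rho_i\le\sigma_{i,\xi}$ for all $i$. Also, $\vec\rho\in W(\xi)$.
On side $i$, call the stages below $\rho_i$ \emph{early}, and the others \emph{late}. We may assume that the same tasks are early throughout $D$.

We next enlarge the sets $F$, so that $(*)$ can be used between $\bp$ and the members of $D\cap M$. Make $\bp$ prepared.
Let $X\in M$ be a countable set covering the items of $\bp$ in $M$ and all $\psi_t^{-1}(t(\eta))$ for low $\eta$, and assume that all members of $D$ have a frame above $X$.
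By Lemma~\ref{fodor}(1), we may assume that the items in $X$ are constant on $D$, and so are the images of $u(\eta)$ under the transitive collapse of $u(\eta')$, for towers $u$ and closed $\eta<\eta'$.
Add to the sets $F$ of $\bp$ the singletons of these items, the copies of these images in its models of height $\eta'$, and the ordinals $\psi_t(\rho_i)$.
In the same way, add to the sets $F$ of each $\bs\in D$ the singletons of the items of $\bp$ in $M\cap W$, and the copies of the low models of $\bp$.
Add also $\psi_{L_{\eta'},u(\eta')}(X)$ and $\psi_{L_{\eta'},u(\eta')}(W(\eta))$, for towers $u$ of $\bs$, open $\eta'$ and open $\eta<\eta'$.
The changes to $D$ are made inside $M$, and we still have a state.

The restriction of this state to $\vec\rho$ is a state that lacks the first task. Let $\dot w\in M$ be an $\Sy_{\vec\rho}$-name for the least $w\in H_{\omega_3}^V$ such that
no member of $\dot\bG$ realizes $\bs\rs\vec\rho$ above $w$ for any $\bs\in D$, if there is such a $w$.
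By the induction hypothesis, some $\bq\le\bp\rs\vec\rho$ realizes some $\bs\rs\vec\rho$ above $\dot w$. Let $\bG\s\Sy_{\vec\rho}$ be generic, with $\bq\in\bG$.

\begin{claim}\label{recur} For every $w\in H^V_{\omega_3}$, some member of $\bG$ realizes the restriction of a member of $D$ above $w$.
\end{claim}
\begin{proof} Let $L$ be the first model of the frame realized by $\bq$. Then $L\prec\fB_\gamma$, and $L$ is active on every side of $\bq$.
As $\gamma<\bar\alpha$, Theorem~\ref{generic} applies, so $\bq$ is $(L,\Sy_{\vec\rho})$-generic. Hence the least counterexample $w$, if any, lies in $L$.
The name $\dot w$ has at most $\aleph_1$ possible values, so $w$ also lies in the later models of the frame. Then $\bq$ shows that $w$ is not a counterexample.
\end{proof}

Let $B=B^\gamma_{\vartheta,j}$, evaluated by $G_0$. Consider the finitely many models $Q=t(\eta)$ of $p_0$ such that $\eta\ge\delta$, $\gamma\in\act_t(\eta)$, $\nu(M,Q)<\vartheta$, and $\vartheta_Q=\min(Q\setminus\nu(M,Q))$ is below $\omega_2$.
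As $G_0$ is generic over $Q$, distinct branches among $B^\gamma_{\vartheta_Q,j'}$, for $j'<\eta$, differ below $\nu(M,Q)$. So at most one of them meets $B$ on level $\nu(M,Q)$.
Hence there is $\lambda\in M\cap\vartheta$ such that:
\begin{itemize}
\item[$(\dagger)$] for all these $Q$ and $j'$, if $B^\gamma_{\vartheta_Q,j'}$ meets $B$ on level $\lambda$, then it meets $B$ on all levels in $M\cap\vartheta\cap\vartheta_Q$.
\end{itemize}
By Claim~\ref{recur}, there are $\bs^1\in D$ and a member of $\bG$ that extends $\bq$, forces $(\dagger)$, and realizes $\bs^1\rs\vec\rho$ above $M$.
Apply Lemma~\ref{norm} to this member, $\bs^1\rs\vec\rho$ and $z=(W,D)$. We get $\rr$, $\bs^2$ and a hull $W^+$. By Lemma~\ref{fresh}, we get a state $(\rr,D^2)$ with $\bs^2\in D^2$ and all bounds equal to $\gamma$.

Let $\bp^+$ be the lift of $\bp$ over $\rr$, and let $\bs^+$ be the lift of $\bs^1$ over $\bs^2$. Give $\bs^+$ the open heights of $\bs^2$.
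For each of $\sigma_{i,\eta}$ and $\varepsilon_\eta$, take the larger of its values in $\bs^1$ and $\bs^2$, reading undefined values as $0$.

\begin{claim} $\bs^+$ is a sketch in $W^+$, and it has a frame of models covering $M$.
\end{claim}
\begin{proof} At each open height, take the model from the realized frame of $\bs^1$ or from the frame of $\bs^2$, according to which has the larger $\varepsilon_\eta$. Clause (S2) is inherited from $\bs^2$.

Each model of the realized frame contains $W^+$, and is active in $r_i$ at its early stages below the value of $\sigma_{i,\eta}$ in $\bs^1$.
By (R1), $b_i$ is active at those of them that lie in $W^+$. So, by the first paragraph of the proof of Lemma~\ref{fresh}, the new anchors agree with those of $\bs^2$ at all early stages in $W^+$.
This gives (S1) at early stages.

At late stages, the anchors act only at the open heights of $\bs^1$, where they agree on $W$ with its anchors. By (S2), the lifted towers watch no late node above the heights of $\bs^1$,
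so the late nodes that they watch lie in $W$. Now (S1) follows from (S1) for $\bs^1$, by $(*)$ and the enlargement of $F$.
\end{proof}

Let $D^+\in M$ be the set of all sketches obtained in this way from some $\bs^1\in D$ that has a frame above $\lambda$, and some $\bs^2\in D^2$ that extends $\bs^1\rs\vec\rho$ and keeps its open heights open.
By the last claim, $D^+$ is large. As tasks, take those of $\bs^2$, and the late tasks of $\bs^1$ other than the first.

\begin{claim} $(\bp^+,D^+)$ is a state.
\end{claim}
\begin{proof} Consider a member of $D^+\cap M$, obtained from $\bs^1,\bs^2\in M$. At early stages, the requirements are those of the state $(\rr,D^2)$.
At late stages, (F1) is inherited from $(\bp,D)$. So are (F2)--(F4), by $(*)$ and the enlargement of the sets $F$, with one possible exception:
a tower $t$ of $p_i^+$ might watch a node $a'\in M\cap t(\delta)$ at a low height $\eta$ that is above all low heights of $\bp$.
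But then $\psi_t(\rho_i)\in t(\eta)$. By Lemma~\ref{trap}(3), $t(\eta)$ meets $[\rho_i,\st(a')]$, so by the definition of the lift, $t$ does not watch $a'$ at $\eta$.

Late nodes are fenced in $\bp^+$ only where they are fenced in $\bp$. So for (F5), it remains to show that the item $a$ of the first task of $\bs^1$ is safe.
A model that fences it at a height $\ge\delta$ is one of the models $Q$ in $(\dagger)$, and $\vartheta_Q=\min(Q\setminus\height(a))$.
Since $\bs^1$ has a frame above $\lambda$, it forces that $a$ is above the node of $B$ on level $\lambda$, and that $a\notin B$.
If $a$ were on $B^\gamma_{\vartheta_Q,j'}$, then by $(\dagger)$, this branch would meet $B$ on the level $\height(a)\in M$. So $a$ would be in $B$.
\end{proof}

The bound $\beta_1>\gamma$ has been removed, and only copies of the bound $\gamma$ have been added. So the induction hypothesis applies to $(\bp^+,D^+)$.
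A system that realizes a member of $D^+\cap M$ above $(v,W)$ realizes the corresponding $\bs^1$ above $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generic}] Let $\mathcal A\in M$ be a maximal antichain, so that $\mathcal A\s M^*$. Every extension of $\bp$ has an extension that is below some $\bu\in\mathcal A$.
Apply Lemmas \ref{norm} and \ref{fresh} to the latter. In the resulting state, keep only the sketches that extend a member of $\mathcal A$; they form a large set, as $\bs$ is among them.
By Lemma~\ref{resolve}, some further extension is below a member of $\mathcal A\cap M$.
\end{proof}

\section{No new branches}\label{secbranches}

We now have Clauses (a) and (b) of Theorem~\ref{induction} for all $\beta\le\alpha$. Fix an $\alpha$-root $N$. All cuts in this section have maximum $\le\alpha$.

For a cut $\vec\gamma$, the set $\PP_{\gamma_i}\cap N$ does not depend on $i$. Let $\mathbb B$ be the complete subalgebra that it generates, and let $H$ denote the generic subset of $\PP_{\gamma_i}\cap N$.
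Call $\langle p_i\mid i<n\rangle\in\prod_i\PP_{\gamma_i}$ \emph{concordant} if the projections of the $p_i$ to $\mathbb B$ have a nonzero meet.
The concordant sequences form a poset equivalent to $\mathbb B*\prod_i(\PP_{\gamma_i}/\dot H)$. The next two lemmas show that $\Sy_{\vec\gamma}$ is a dense subset of it.

\begin{lemma}\label{sg} Every system is concordant.
\end{lemma}
\begin{proof} We may assume that the cut is constant, with value $\gamma$, and that $\bp$ is prepared with top $P\prec\fB^1_\alpha$. Let $R=P\cap N$, so that $R\in N$.
Consider the twins $P'\prec\fB^1_\alpha$ of $P$ for which $N'=\psi_{P,P'}(N)$ satisfies $P'\cap N'=R$. For every $v\in N$, there is one with $v\in N'$, namely $P$. By elementarity, this is true for every $v$.
So we may choose such twins $P_\zeta$, for $\zeta<\omega_2$, each having all the earlier ones inside its image $N_\zeta$ of $N$.
Let $\psi_\zeta=\psi_{P,P_\zeta}$, and let $p^i_\zeta$ be the image of $p_i$. As $\alpha\in R$, we have $\psi_\zeta(\gamma)\le\alpha$.
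Because $\bp$ is a system, the conditions $p^0_{\zeta_0},\dots,p^{n-1}_{\zeta_{n-1}}$, regarded as systems over the empty root, are aligned over $R$ whenever $\zeta_0<\dots<\zeta_{n-1}$.

We claim that they have a common extension, for arbitrarily large such indices. The proof is by induction on the largest stage $\beta\in R$ of an item. If there is none, use Lemma~\ref{twin}(2).
Otherwise, by the induction hypothesis for $\bp\rs\beta$ and the chain condition of $\PP_\beta$, the hypothesis of Lemma~\ref{select} holds. This proves the claim. Let $G\s\PP_\alpha$ be a generic filter containing such an extension.

If $\bp$ is not concordant, then there are codes $c_i\in P$ over $N$, with atoms from $\PP_\gamma$, such that $p_i$ forces $c_i$, while the conjunction of the $c_i$ is forced to be false.
The code $\psi_{\zeta_i}(c_i)$ is true of $G$. By Theorem~\ref{induction}(b), $G\cap\PP_{\psi_{\zeta_i}(\gamma)}$ is generic over $P_{\zeta_i}$. All atoms in these models come from $R$, and are fixed by the isomorphisms.
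So, by induction on rank as in Lemma~\ref{sym}, every $\psi_{\zeta_0}(c_i)$ is true of $G$. This is a contradiction.
\end{proof}

\begin{lemma}\label{eq} Every concordant sequence extends to a system.
\end{lemma}
\begin{proof} In a forcing extension, take generic filters $G_i\ni p_i$ with the same intersection $H$ with $N$. By the chain condition, the same nodes of $N$ occur as items in all the $G_i$.

We first find prepared conditions $q_i\in G_i$ below $p_i$, whose tops $P_i$ contain $N$, and which have the same items in $N$.
Start with any prepared $q_i$, and let $\beta$ be the largest stage at which their items in $N$ differ. Take a prepared $r_i\le q_i$ in $G_i$ that includes all these items of stage $\beta$.
Delete from $r_i$ all other items of stage $\ge\beta$ that are not in $q_i$. Lower the caps above $\beta+1$ to $\beta+1$, except that for each tower $t$ of $q_i$ with $m_t>\beta+1$, we retain one refinement with cap $m_t$.
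The result is a condition: (R3) is inherited from $r_i$ up to stage $\beta$, and from $q_i$, by $(*)$, above it. It is prepared, lies in $G_i$ and extends $q_i$.
The largest stage of disagreement has dropped, so this process terminates.

Let $\delta=\max_i\delta_{P_i}$. Take a prepared $r_i\le q_i$ in $G_i$ whose top $Q_i$ contains all of $q_0,\dots,q_{n-1}$.
Extend $G_i$ to a generic subset of $\PP_\alpha$. The latter is generic over $N$, so it contains the image $r_i'\in N$ of $r_i$ under an isomorphism $\psi_i$ from $Q_i$ onto a twin covering $Q_i\cap N$.
As $\psi_i$ fixes $\min(N\setminus\gamma_i)$, we have $\psi_i(\gamma_i)\le\gamma_i$, so $r_i'\in H$. Let $s$ be a common extension of all $r_i'$.

Each tower of $\psi_i(q_i)$ has a refinement in $s$ that passes through $\psi_i[Q_i]$. Lower its cap to the original value.
Using Lemma~\ref{splice}, make all of these refinements follow a single one, of cap $\psi_i(\gamma_i)$, from $\psi_i(P_i)$ on.
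Cut them off above $\delta$, and pull them back by $\psi_i$. The required elementarity is preserved, because $Q_i$ and its twin are active.
Let $q_i^*$ consist of these towers, the heights $\le\delta$ of $s$, and the set $F$ and the items of $q_i$.

All towers of $q_i^*$ end in one model of height $\delta$, which contains $N$ and covers $P_i$. Every node present on side $i$ lies in this model, including the nodes of $N$ present on other sides.
All the $\psi_i$ fix $N(\delta)$ pointwise. So (R1), and (R2) for nodes present at positive heights, are inherited from $s$, both within and between the sides; the witnesses are necessarily below $\delta$.
For items, (R2) and (R3) are inherited from $q_i$ by $(*)$. Thus $\langle q_i^*\mid i<n\rangle$ is a system, as required.
\end{proof}

\begin{fact}[\cite{Ung}]\label{unger} If $\kappa$ is regular and uncountable, and $\mathbb Q\times\mathbb Q$ has the $\kappa$-cc, then $\mathbb Q$ adds no cofinal branch to a $\kappa$-tree.
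\end{fact}

\begin{corollary}\label{good} All cuts are good.
\end{corollary}
\begin{proof} By induction on the maximum, for cuts of all lengths at once. The chain condition is given by Lemma~\ref{cc}, and the second requirement by Lemmas \ref{sg} and \ref{eq}.
For the third, $V[\bG]$ is an extension of $V[G_i]$ by the product $\mathbb Q$ of the other quotients. The chain condition for the cut that lists each of the other sides twice shows that $\mathbb Q\times\mathbb Q$ has the $\aleph_2$-cc in $V[G_i]$.
Apply Fact~\ref{unger}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{induction}(c)] Let $\vartheta=N\cap\omega_2$, so that $\cf(\vartheta)=\omega_1$. By the chain condition, the ordering of $T_\alpha\rs\vartheta$ is determined by $H$.
Towards a contradiction, suppose that $p$ forces that $\dot B$ is a cofinal branch of this tree that is not in $V[H]$.
By Lemmas \ref{sg} and \ref{eq}, the two sides of $\Sy_{\langle\alpha,\alpha\rangle}$ are mutually generic over $V[H]$. So $\langle p,p\rangle$ forces that the two evaluations of $\dot B$ are distinct.

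Let $M\prec\fB^1_\alpha$ be a model containing $N$, $p$ and $\dot B$, and let $\sigma=\sup(M\cap\vartheta)$. Take $r\le p$ in which $M$ is active, and which forces that $\dot B$ passes through a specific node $y$ on level $\sigma$.
Then $\langle r,r\rangle$ is a system. By Corollary~\ref{good} and Theorem~\ref{generic}, it is $(M,\Sy_{\langle\alpha,\alpha\rangle})$-generic.
So it forces that the two evaluations of $\dot B$ differ on a level in $M\cap\vartheta$. But both pass through $y$. This is a contradiction.
\end{proof}

This completes the induction, and with it the proof of Theorem~\ref{main}.

\end{document}
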